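\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

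\begin{document}

\title{Moduli of 3-Manifolds and Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Borel localization is applied to spaces of sphere systems. This shows that, in all but finitely many degrees, the rational cohomology of the moduli space of a closed oriented non-prime 3-manifold is the cohomology of its moduli space of circle actions. For the doubled handlebody of genus $g$, every degree $k\geq 9g-9$ is computed by the moduli spaces of Riemann surfaces with first Betti number $g$.
\end{abstract}

\maketitle

\section{Introduction}

Work of Kontsevich and Costello (\cite{Kon,Cos}) turns a cyclic $A_\infty$ algebra into a 2-dimensional field theory, whose partition functions are cohomology classes on moduli spaces of Riemann surfaces. Cooper (\cite{Coo}) studied a ``classical limit'' of this construction. In it, $A_\infty$ algebras are replaced by $C_\infty$ algebras, and surfaces are replaced by the doubled handlebodies
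$$U_g=\#^g S^1\times S^2$$
and their relatives with boundary. His cobordism category is built from mapping class groups, so that $U_g$ contributes the rational homology of $\Out(F_g)$. He calls this ``level 0''. A 3-dimensional field theory in the full sense has its partition functions on the moduli space $B\Diff^+(U_g)$. One would like to know the cohomology of this space, and how it is related to the surfaces with which the story began.

Recent work of Boyd, Bregman and Steinebrunner has made moduli spaces of reducible 3-manifolds accessible. They proved Kontsevich's conjecture that $B\Diff_\partial(M)$ is homotopy finite when $\partial M\neq\emptyset$, and deduced that $B\Diff(M)$ has finite type when $M$ is closed \cite{BBS1}. In \cite{BBS2} they computed the rational cohomology ring of $B\Diff^+(U_2)$, and evaluated its generators on two bundles coming from circle actions. Lelkes computed the ring for a sum of two generic lens spaces \cite{Lel}. Hatcher has announced a calculation in the limit $g\to\infty$ \cite{Hat50}. For fixed $g\geq3$ we know of no calculation in high degrees.

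We carry out this calculation for all non-prime 3-manifolds at once. For a circle subgroup $T\subset\Diff^+(M)$, write $N(T)$ for its normalizer.

\begin{theorem}\label{main}
Let $M$ be a closed, connected, oriented 3-manifold which is a non-trivial connected sum. There is an integer $k_0$ such that restriction
$$H^k(B\Diff^+(M);W)\longrightarrow\bigoplus_{[T]}H^k(BN(T);W)$$
is an isomorphism for all $k\geq k_0$ and all local systems $W$ of rational vector spaces. The sum is over the finitely many conjugacy classes of circles in $\Diff^+(M)$. If $M=U_g$ with $g\geq2$ then one can take $k_0=9g-9$.
\end{theorem}

This determines which closed non-prime 3-manifolds satisfy the rational form of Kontsevich's finiteness, and it describes the failure for all of the others.

\begin{corollary}\label{ring}
Let $M$ be as above and set $R=H^*(B\Diff^+(M);\Q)$.
\begin{enumerate}
\item If some prime summand of $M$ is neither a lens space nor $S^1\times S^2$, then $R$ is finite dimensional.
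\item Otherwise $R$ is a finitely generated algebra of Krull dimension one, and its Betti numbers are eventually 4-periodic. Its minimal primes correspond bijectively to the conjugacy classes of circles in $\Diff^+(M)$.
\end{enumerate}
\end{corollary}

The orbit space of a circle action is a surface, and this is how Riemann surfaces return. Let $\Sigma_{h,s}$ be the oriented surface of genus $h$ with $s$ boundary circles, and set
$$\Mod_{h,s}=\pi_0\Diff^+(\Sigma_{h,s}),\qquad V_{h,s}=H_1(\Sigma_{h,s};\Q).$$
Boundary circles may be rotated and permuted, so $\Mod_{h,s}$ is the orbifold fundamental group of the moduli space of genus $h$ Riemann surfaces with $s$ unordered marked points. An orientation reversing diffeomorphism acts as an involution on $H^*(\Mod_{h,s};\Lambda^bV_{h,s})$. We denote its eigenspaces by a superscript $\pm1$.

\begin{theorem}\label{handle}
If $g\geq2$ and $k\geq9g-9$ then
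$$H^k(B\Diff^+(U_g);\Q)\;\cong\;\bigoplus_{\substack{2h+s=g+1\\ s\geq1}}\ \bigoplus_{a+b+2j=k}H^a\big(\Mod_{h,s};\Lambda^bV_{h,s}\big)^{(-1)^{b+j}}.$$
\end{theorem}

So the moduli space of a single doubled handlebody contains the whole rational cohomology of every moduli space of curves $\cM_h$ with $2\leq h\leq g/2$, repeated with period four. In section \ref{classical} we deduce that its periodic Betti numbers grow super-exponentially with $g$, and that for $g\geq8$ it has cohomology in infinitely many odd degrees. The groups in which Costello's partition functions take values all occur in this periodic part. Classes from level 0 vanish above degree $2g-3$. We do not compute the degrees below $k_0$, and we treat closed manifolds only.

The formula in theorem \ref{main} has the shape of the localization theorem of Borel and Quillen for compact groups \cite{Qui}, and of Brown's formula for Farrell cohomology \cite[Chapter X]{Bro}. Neither applies to $\Diff^+(M)$ directly. The decomposition of $B\Diff^+(M)$ into framed configuration spaces indexed by graphs is due to Boyd, Bregman and Steinebrunner \cite{BBS1,BBS2}, following a proposal of Hatcher. Our contribution is to make this decomposition compatible with all circle actions, and to identify its fixed points with Harer's spines of Teichm\"uller spaces. Localization of configuration spaces of Euclidean space to an axis of rotation has been used before, by Moseley \cite{Mos} and by Khoroshkin and Willwacher \cite{KW}.

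\section{Groups and Circles}

This section introduces a number which measures how well the circles in a group account for its cohomology. Local systems are always systems of rational vector spaces, and \emph{equivalence} means weak homotopy equivalence. Diffeomorphism groups carry the $C^\infty$ topology.

\subsection{Borel Constructions}

If a topological group $G$ acts on a space $X$, then $B(G,X)$ denotes the homotopy quotient, realized as the classifying space of the action groupoid. A \emph{circle} in $G$ is a subgroup isomorphic to $\SO(2)$.

\begin{definition}{($B_\circ$)}
Consider the topological groupoid whose objects are the pairs $(T,x)$, where $T$ lies in the discrete set of circles in $G$ and $x\in X^T$. Its morphisms are the elements $\gamma\in G$, viewed as arrows $(T,x)\to(\gamma T\gamma^{-1},\gamma x)$. Let $B_\circ(G,X)$ be its classifying space. There is a natural map
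$$B_\circ(G,X)\simeq\coprod_{[T]}B(N_G(T),X^T)\longrightarrow B(G,X).$$
We refer to this map as the \emph{pair} of $(G,X)$. When $X$ is a point it is left out of the notation.
\end{definition}

\begin{definition}{($\delta$)}
Let $\delta(G,X)$ be the supremum of the integers $k$ such that
$$H^k(B(G,X),B_\circ(G,X);W)\neq0$$
for some local system $W$ on $B(G,X)$.
\end{definition}

Restriction to $B_\circ(G,X)$ is an isomorphism in degrees greater than $\delta(G,X)$. So theorem \ref{main} amounts to a bound on $\delta(\Diff^+(M))$.

Call $X$ \emph{tame} if the $G$-orbits in $X$, and the $N_G(T)$-orbits in each $X^T$, are open and the orbit maps are fibre bundles. A homogeneous space of a compact Lie group is tame \cite[II.5.7]{Bre}. The spaces of embeddings and of submanifolds that appear below are tame by the isotopy extension theorem. For the fixed sets one uses its equivariant form, which is obtained by averaging vector fields over $T$.

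\begin{lemma}\label{formal}\
\begin{enumerate}
\item A $G$-map $X\to X'$ which is an equivalence, and an equivalence on $T$-fixed points for every circle $T$, induces an equivalence of pairs.
\item If $X$ is tame, then the pair of $(G,X)$ is equivalent to the disjoint union of the pairs of the stabilizers $G_x$, one for each orbit.
\item If $H\subset G$ is an open normal subgroup of finite index then $\delta(G)\leq\delta(H)$.
\item If $X_\bullet$ is a semi-simplicial $G$-space then
$$\delta(G,\|X_\bullet\|)\leq\sup_p\,(p+\delta(G,X_p)).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2), the $G$-orbits of objects $(T,x')$ with $x'\in Gx$ correspond to the conjugacy classes of circles in $G_x$, and the stabilizer of $(T,x)$ is $N_{G_x}(T)$. By (2), the pair of $H$ is equivalent to the pair of $(G,G/H)$. This is a finite cover of the pair of $G$, so (3) follows by transfer. Taking fixed points commutes with realization, so (4) follows from the spectral sequence of the skeleton filtration.
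\end{proof}

\subsection{Compact Groups}

The next lemma is the form of Borel localization that we need.

\begin{lemma}\label{compact}
Suppose that a compact Lie group $K$ acts smoothly on a manifold $X$, and that every isotropy group has rank at most one. Then $\delta(K,X)\leq\dim X$.
\end{lemma}

\begin{proof}
By \cite{Ill}, $X$ is a $K$-CW complex with cells $K/H\times D^i$, where $i\leq\dim X$. Filtering by skeleta and using lemma \ref{formal}(2), it is enough to show that $\delta(H)\leq0$ for each isotropy group $H$.

If $H$ is finite then $B_\circ H$ is empty, and $BH$ has no rational cohomology in positive degrees. If $H$ has rank one then its circles are its maximal tori, so they are all conjugate. The fibre $H/N_H(T)$ of $B_\circ H\to BH$ is a point or $\R P^2$. Both are rationally acyclic, so the relative cohomology vanishes.
\end{proof}

\section{Circle Actions on 3-Manifolds}

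Here we collect what is needed about circle actions and about irreducible manifolds. Manifolds are connected and oriented, and actions are smooth and effective. The term \emph{lens space} excludes $S^3$ and $S^1\times S^2$.

\subsection{Orbit Surfaces}\label{orbit}

\begin{theorem}{\rm(Raymond \cite{Ray}, see also \cite{Orl})}\label{raymond}
Let the circle act on a closed 3-manifold $M$. The orbit space $\Sigma$ is a compact oriented surface, and its boundary is the image of the fixed set. Finitely many interior points of $\Sigma$, the \emph{cone points}, correspond to orbits with non-trivial finite isotropy.

If $\partial\Sigma=\emptyset$ then $M$ is prime. Suppose that $\Sigma$ has genus $h$ and $s\geq1$ boundary circles. Then the action is classified, up to orientation preserving equivariant diffeomorphism, by $h$, $s$ and the isotropy representations $(\alpha_i,\beta_i)$ at the cone points. All values of these invariants occur, and $M$ is the connected sum of $2h+s-1$ copies of $S^1\times S^2$ with the lens spaces $L(\alpha_i,\beta_i)$.
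\end{theorem}

By uniqueness of prime decompositions, a non-prime manifold admits only finitely many circle actions up to conjugacy. It admits one precisely when its summands are lens spaces and copies of $S^1\times S^2$.

The actions without cone points have a simple model.

\begin{definition}{($M_\Sigma$)}
Let $\Sigma$ be a compact surface with non-empty boundary, and let $\rho:\Sigma\to[0,\infty)$ be a defining function for $\partial\Sigma$. Set
$$M_\Sigma=\{(x,w)\in\Sigma\times\C:|w|^2=\rho(x)\},$$
and let the circle $T$ act on the coordinate $w$.
\end{definition}

For instance, $M_{D^2}=S^3$ and $M_{\Sigma_{h,s}}\cong U_{2h+s-1}$. A smooth map $u:\Sigma\to S^1$ acts on $M_\Sigma$ by $(x,w)\mapsto(x,u(x)w)$. An orientation preserving diffeomorphism $\psi$ of $\Sigma$ acts by
$$(x,w)\mapsto\Big(\psi(x),\sqrt{\rho(\psi(x))/\rho(x)}\;w\Big).$$
If $\psi$ reverses orientation, we use the same formula with $\bar w$ in place of $w$ on the right.

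\begin{lemma}\label{normalizer}
The normalizer of $T$ in $\Diff^+(M_\Sigma)$ is $C^\infty(\Sigma,S^1)\rtimes\Diff(\Sigma)$. The centralizer is $C^\infty(\Sigma,S^1)\rtimes\Diff^+(\Sigma)$.
\end{lemma}

\begin{proof}
Near a fixed circle, $M_\Sigma$ has coordinates $(y,w)$ and $\Sigma$ has coordinates $(y,|w|^2)$. By Whitney's theorem on even functions, a smooth invariant function is a smooth function of $(y,|w|^2)$, and a smooth function $F$ with $F(y,tw)=tF(y,w)$ is $w$ times an invariant one. So an element of the normalizer induces a diffeomorphism of $\Sigma$. Since it preserves the orientation of $M_\Sigma$, it commutes with $T$ exactly when this diffeomorphism preserves orientation. If it induces the identity of $\Sigma$, then it is multiplication by a smooth map $u:\Sigma\to S^1$.
\end{proof}

\subsection{Irreducible Manifolds}

The following statement summarizes the generalized Smale conjecture and related results. It is due to Hatcher, Ivanov, Gabai, Hong--Kalliongis--McCullough--Rubinstein, McCullough--Soma and Bamler--Kleiner, see \cite{Hat83,BK1,BK2} and the references there. The assertion about $\pi_0$ is due to McCullough in the Haken case \cite{McC}; in the other cases the group is finite.

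\begin{theorem}\label{smale}
Let $P$ be a closed irreducible 3-manifold.
\begin{enumerate}
\item If $P$ has a round metric, then $\Isom^+(P)\to\Diff^+(P)$ is an equivalence.
\item In general, the identity component of $\Diff^+(P)$ contains a compact connected Lie subgroup whose inclusion is an equivalence, and $\pi_0\Diff^+(P)$ has finite virtual cohomological dimension.
\end{enumerate}
\end{theorem}

We also need an equivariant version of part (1).

\begin{lemma}\label{linear}
Let $P$ be $S^3$ or a lens space, with its round metric. The inclusion $\Isom^+(P)\to\Diff^+(P)$ induces a bijection on conjugacy classes of circle actions $\varphi:S^1\to\Diff^+(P)$ with fixed points. If $\varphi$ is such an action by isometries, then its centralizer in $\Isom^+(P)$ is a 2-torus, and the inclusion of this torus in the centralizer in $\Diff^+(P)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/\alpha}$, and let $\Lambda$ be the group generated by $(z,w)\mapsto(\zeta z,\zeta^\beta w)$, with $\beta$ prime to $\alpha$. Call $S^3/\Lambda$, with the action $t\cdot(z,w)=(z,tw)$, a \emph{model}.

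An isometric action with fixed points lifts to $S^3$, where it is conjugate in $\SO(4)$ to the rotation of $w$. The deck group commutes with this rotation. So the action is equivariantly isometric to a model. Distinct models have distinct isotropy representations, so they are not equivariantly diffeomorphic. Conversely, by theorem \ref{raymond}, every smooth action on $P$ with fixed points is equivariantly diffeomorphic to a model. This model is isometric to $P$ by the classification of lens spaces. All of these identifications preserve orientation, and the first claim follows.

A diffeomorphism in the centralizer lifts to a diffeomorphism of $S^3=M_{D^2}$ which commutes with the circle and normalizes $\Lambda$. The group $\Lambda$ acts faithfully on $D^2$ by rotations, and conjugation by $\Diff^+(D^2)$ preserves rotation numbers. So the lift commutes with $\Lambda$. By lemma \ref{normalizer} the centralizer is
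$$\big(C^\infty(D^2,S^1)^{\Z/\alpha}\rtimes\Diff^+(D^2)^{\Z/\alpha}\big)/\Lambda.$$
The first factor is equivalent to the constant maps. The second is equivalent to $\SO(2)$, because it acts transitively on the contractible space of invariant conformal structures \cite{ES}, with stabilizer $\SO(2)$, or $PSL_2(\R)$ when $\alpha=1$. The resulting torus $(\SO(2)\times\SO(2))/\Lambda$ is the centralizer in $\Isom^+(P)$.
\end{proof}

\section{Spaces of Spheres}

In this section $M$ is a closed 3-manifold which is a non-trivial connected sum, and $D=\Diff^+(M)$. We first reduce the pair of $D$ to the pairs of the stabilizers of sphere systems. We then replace each stabilizer by a compact group acting on a finite dimensional manifold.

\subsection{A Theorem of Boyd, Bregman and Steinebrunner}

Let $S\subset M$ be a disjoint union of embedded 2-spheres. Cut $M$ along $S$ and fill the resulting boundary spheres with balls. This gives one closed manifold $P_v$ for each vertex $v$ of the dual graph $\Gamma$ of $S$. The edges of $\Gamma$ are the spheres.

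\begin{definition}{($\Sep$)}
The submanifold $S$ is a \emph{separating system} if every $P_v$ is irreducible, and $v$ has valence at least three whenever $P_v\cong S^3$. The separating systems form a poset under inclusion, with the $C^\infty$ topology. Let $\Sep_p(M)$ be the space of chains $S_0\subsetneq\cdots\subsetneq S_p$.
\end{definition}

\begin{theorem}{\rm(\cite{BBS1})}\label{bbs}
The space $\|\Sep_\bullet(M)\|$ is weakly contractible.
\end{theorem}

Suppose that the prime decomposition of $M$ has $g$ copies of $S^1\times S^2$ and $r$ irreducible summands. Then $\Gamma$ has rank $g$, and exactly $r$ of the $P_v$ differ from $S^3$. The valence condition implies that $\Gamma$ has at most $3g+2r-3$ edges. In particular, $\Sep_p(M)$ is empty for large $p$. By the disc theorem, the $D$-orbit of $S$ is determined by the graph $\Gamma$ labelled by the oriented manifolds $P_v$. So $D$ has finitely many orbits on each $\Sep_p(M)$.

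\subsection{Invariant Spheres}

\begin{proposition}\label{fixed}
For every circle $T\subset D$, the space $\|\Sep_\bullet(M)\|^T$ is weakly contractible.
\end{proposition}

\begin{proof}
Let $\Sigma=M/T$, and let $\Sigma^\circ$ be its interior with the cone points removed. Since $M$ is not prime, theorem \ref{raymond} shows that $\partial\Sigma\neq\emptyset$ and $\chi(\Sigma^\circ)<0$.

If $S$ is $T$-invariant then so is each of its spheres. An element of $T$ which fixes a sphere pointwise also fixes its normal direction, so it is the identity. Hence $T$ acts effectively on each sphere. Such an action has two fixed points, and all other orbits are free. So each sphere is the preimage of a neatly embedded arc in $\Sigma$ which misses the cone points. Conversely, the preimage of such an arc is an invariant sphere. This identifies invariant sphere systems with systems of disjoint arcs.

Each $P_v$ inherits a circle action, whose orbit space is the corresponding region of $\Sigma$ cut along the arcs. By theorem \ref{raymond}, $P_v$ is irreducible exactly when this region is a disc with at most one cone point. It is $S^3$ exactly when the region is a disc with no cone point. The valence of $v$ is the number of arcs in the boundary of the region, counted with multiplicity. So invariant separating systems correspond to systems of essential, pairwise non-isotopic arcs which cut $\Sigma$ into discs, each with at most one cone point.

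The space of such arc systems in a fixed isotopy class is weakly contractible. Indeed, the identity component of the group of diffeomorphisms of $\Sigma$ fixing the cone points is contractible, since $\chi(\Sigma^\circ)<0$ \cite{ES,Gra}, and it acts transitively on this space. The stabilizer preserves each arc and each of its sides. It is contractible by Smale's theorem for the disc \cite{Sma}.

A chain is determined by its largest system and a choice of subsystems. So $\Sep_\bullet(M)^T$ is levelwise equivalent to the nerve of the discrete poset of isotopy classes of these arc systems. Collapse each boundary circle of $\Sigma$ to a marked point, and regard the cone points as punctures at which no arc ends. The poset is then Harer's spine of the decorated Teichm\"uller space, which is contractible \cite[Theorems 1.3 and 2.1]{Har}.
\end{proof}

\begin{definition}{($D_S$)}
For a separating system $S$, let $D_S\subset D$ be the subgroup which preserves each sphere of $S$ and each of its two sides.
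\end{definition}

\begin{corollary}\label{reduce}
We have $\delta(D)\leq\sup\,(p+\delta(D_{S_p}))$, where the supremum is over all chains $S_0\subsetneq\cdots\subsetneq S_p$.
\end{corollary}

\begin{proof}
By theorem \ref{bbs}, proposition \ref{fixed} and lemma \ref{formal}(1), $\delta(D)=\delta(D,\|\Sep_\bullet(M)\|)$. The stabilizer of a chain contains $D_{S_p}$ as an open normal subgroup of finite index. Now apply parts (4), (2) and (3) of lemma \ref{formal}.
\end{proof}

\subsection{From Spheres to Configurations}\label{config}

Fix a separating system $S$. Let $V$ and $E$ be the sets of vertices and edges of $\Gamma$. Let $H(v)$ be the set of half edges at $v$, and let $e(h)$ be the edge which contains the half edge $h$. Let $\mathbb B\subset\R^3$ be the closed ball of radius $2$. Define
$$\cE=\prod_{v\in V}\Emb^+\Big(\coprod_{h\in H(v)}\mathbb B,\,P_v\Big),\qquad\cG=\prod_{v\in V}\Diff^+(P_v)\times\SO(3)^E.$$
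The group $\cG$ acts on $\cE$ by $((f_v),(k_e))\cdot\varepsilon_h=f_v\circ\varepsilon_h\circ k_{e(h)}^{-1}$ for $h\in H(v)$. The action is transitive by the disc theorem.

\begin{proposition}\label{embed}
The pair of $D_S$ is equivalent to the pair of $(\cG,\cE)$.
\end{proposition}

\begin{proof}
Let $A=\{x\in\R^3:\frac12\leq|x|\leq2\}$. A \emph{system of necks} is a collection of disjoint orientation preserving embeddings $n_e:A\to M$ such that $n_e$ takes the unit sphere to the sphere $e$ of $S$, respecting a chosen coorientation. Let $\cN$ be the space of systems of necks modulo $\SO(3)^E$. The group $D_S$ acts transitively on $\cN$.

By uniqueness of tubular neighborhoods, $\cN$ is equivalent to $(\Diff^+(S^2)/\SO(3))^E$, which is contractible \cite{Sma}. Let $T\subset D_S$ be a circle. By the equivariant tubular neighborhood theorem, $\cN^T$ is equivalent to the $T$-fixed set of the same product. On each sphere $T$ is conjugate to a rotation, and the centralizer of a rotation in $\Diff^+(S^2)$ is
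$$C^\infty([0,1],S^1)\rtimes\Diff^+([0,1])\simeq\SO(2).$$
The fixed set in each factor is the quotient of this group by $\SO(2)$. So $\cN^T$ is weakly contractible. By lemma \ref{formal}(1) and (2), the pair of $D_S$ is equivalent to the pair of the stabilizer $D_S'$ of a point of $\cN$. This is the group of elements of $D_S$ which act on each neck by a rotation.

A system of necks determines a point $\varepsilon\in\cE$. We recover $M$ from the $P_v$ by removing the sets $\varepsilon_h(\{|x|<\frac12\})$, and identifying $\varepsilon_h(x)$ with $\varepsilon_{h'}(-x/|x|^2)$ for each edge $\{h,h'\}$ and each $x\in A$. This identification preserves orientation and commutes with $\SO(3)$. An element of $D'_S$ extends over the balls by rotations, and this identifies $D_S'$ with the stabilizer $\cG_\varepsilon$. Another application of lemma \ref{formal}(2) completes the proof.
\end{proof}

If a circle $T\subset\cG$ fixes a point of $\cE$, then it acts effectively on the connected manifold obtained by gluing. A non-trivial element of $T$ cannot fix an open subset of this manifold. It follows that
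\begin{equation}\tag{$*$}
\parbox{0.82\textwidth}{$T$ projects injectively to every factor of $\cG$, and it has fixed points on every $P_v$.}
\end{equation}

\begin{definition}{($K$, $\cC$)}
If every $P_v$ is $S^3$ or a lens space, give each $P_v$ a round metric and set $K_v=\Isom^+(P_v)$. Otherwise, let $K_v$ be the group in theorem \ref{smale}(2), and choose a $K_v$-invariant metric on $P_v$. In both cases set
$$K=\prod_vK_v\times\SO(3)^E\subset\cG,\qquad\cC=\prod_v\Conf^{\mathrm{fr}}_{H(v)}(P_v).$$
Here $\Conf^{\mathrm{fr}}_{H(v)}(P_v)$ is the manifold of configurations of distinct points indexed by $H(v)$, each with an oriented orthonormal frame.
\end{definition}

The manifold $\cC$ has dimension $12|E|$. Taking the centre of each ball, together with the orthogonal part of the polar decomposition of the derivative there, defines a $K$-map $\cE\to\cC$. By the equivariant tubular neighborhood theorem, it is an equivalence, and an equivalence on the fixed points of every circle in $K$.

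\begin{lemma}\label{isotropy}
Every isotropy group of $K$ on $\cC$ projects injectively to every factor of $K$.
\end{lemma}

\begin{proof}
Suppose that $((f_v),(k_e))$ fixes a point of $\cC$. For $h\in H(v)$, the isometry $f_v$ fixes the point labelled $h$, and its derivative in the given frame is $k_{e(h)}$. So $f_v=1$ if and only if $k_{e(h)}=1$. The claim follows because $\Gamma$ is connected.
\end{proof}

\begin{proposition}\label{model}
If every $P_v$ is $S^3$ or a lens space, then the pair of $D_S$ is equivalent to the pair of $(K,\cC)$, and $\delta(D_S)\leq12|E|$.
\end{proposition}

\begin{proof}
The inclusion $K\to\cG$ is an equivalence by theorem \ref{smale}(1). Apply lemma \ref{linear} to each factor. It shows that $K$ and $\cG$ have the same conjugacy classes of homomorphisms $\varphi$ from $S^1$ whose image satisfies $(*)$, and that the centralizers are equivalent. In either group, the centralizer has index two in the normalizer of the image if $\varphi$ is conjugate to $\varphi^{-1}$, and is equal to it otherwise. So $K$ and $\cG$ have the same conjugacy classes of circles satisfying $(*)$, and the normalizers are equivalent.

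No other circle has fixed points on $\cE$. So the pair of $(K,\cE)$ is equivalent to the pair of $(\cG,\cE)$. It is also equivalent to the pair of $(K,\cC)$, by lemma \ref{formal}(1). By lemma \ref{isotropy} the isotropy groups on $\cC$ embed in $\SO(3)$, so the bound follows from lemma \ref{compact}.
\end{proof}

\begin{proposition}\label{other}
If some $P_v$ is neither $S^3$ nor a lens space then
$$\delta(D_S)\leq12|E|+\sum_v\operatorname{vcd}\pi_0\Diff^+(P_v).$$
\end{proposition}

\begin{proof}
By theorem \ref{raymond}, such a $P_v$ has no circle action with fixed points. So $B_\circ(\cG,\cE)$ is empty by $(*)$. By lemma \ref{isotropy}, the isotropy groups of $K$ on $\cC$ contain no circle, so they are finite. By theorem \ref{smale}(2), the fibre of $B(\cG,\cE)\to B\pi_0\cG$ is equivalent to $B(K,\cC)$. By lemma \ref{compact}, this fibre has no cohomology above degree $12|E|$, for any local system. The Serre spectral sequence gives the bound.
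\end{proof}

\begin{proof}[Proof of theorem \ref{main}, except for the value of $k_0$]
The number of edges of $\Gamma$ is bounded in terms of $M$. The $P_v$ other than $S^3$ are the irreducible summands of $M$, and $\pi_0\Diff^+(S^3)$ is trivial. So propositions \ref{model} and \ref{other} bound $\delta(D_S)$ independently of $S$. By corollary \ref{reduce}, $\delta(D)$ is finite. Finally, $B_\circ D\simeq\coprod_{[T]}BN(T)$.
\end{proof}

\begin{remark}
Some hypothesis on $M$ is needed. A 2-torus acts on $S^3$, and $\Diff^+(S^3)\simeq\SO(4)$ contains infinitely many conjugacy classes of circles. In the proof above, it is the spheres of $S$ that force the isotropy groups into $\SO(3)$.
\end{remark}

\section{Normalizers and Periodicity}

We keep the notation of the previous section and turn to the right hand side of theorem \ref{main}. Let $T\subset D$ be a circle, and let $Z\subset N(T)$ be its centralizer. Coefficients are now $\Q$.

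\begin{proposition}\label{chern}
There is a class $c\in H^2(BZ)$ which restricts to a generator of $H^2(BT)$, and which is sent to $-c$ by any element of $N(T)$ not in $Z$. Moreover,
$$H^*(BZ)\cong H^*(B(Z/T))\otimes\Q[c],$$
and $H^*(B(Z/T))$ is finite dimensional.
\end{proposition}

\begin{proof}
Let $M^\circ\subset M$ be the union of the free orbits, so that $M^\circ/T=\Sigma^\circ$. Since $T$ is central in $Z$, the map $B(Z,M^\circ)\to B(Z,\Sigma^\circ)$ is a principal $T$-bundle. Let $\eta$ be its Euler class. The fibre $\Sigma^\circ$ of $B(Z,\Sigma^\circ)\to BZ$ is homotopy finite, and $\chi(\Sigma^\circ)\neq0$. Let $\tau$ be the Becker--Gottlieb transfer of this fibration \cite{BG}, and set
$$c=\tau(\eta)/\chi(\Sigma^\circ).$$
Over $BT$ the total space is $\Sigma^\circ\times BT$. Since $H^2(\Sigma^\circ)=0$, the class $\eta$ is then pulled back from a generator of $H^2(BT)$. So $c$ restricts to this generator. An element of $N(T)$ not in $Z$ inverts $T$, so it negates $\eta$ and $c$. The isomorphism is the Leray--Hirsch theorem for $BT\to BZ\to B(Z/T)$.

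It remains to show that $H^*(BZ)$ is a finitely generated $\Q[c]$-module. Since $M$ has a circle action, proposition \ref{model} applies to every separating system. By lemma \ref{linear} and $(*)$, only finitely many conjugacy classes of circles $T'\subset K$ have fixed points on $\cC$. For each of them, $\cC^{T'}$ is a product of configuration spaces of circles with a torus of frames, so it is homotopy finite. Thus $B_\circ D_S$ has finitely many components. Since $D$ has finitely many orbits on $\Sep_p(M)$, it follows that $Z$ has finitely many orbits on $\Sep_p(M)^T$. By proposition \ref{fixed}, the skeleton spectral sequence and transfer, it is enough to show that $H^*(B(Z\cap D_S))$ is finitely generated over $\Q[c]$ for each $T$-invariant system $S$.

By proposition \ref{model}, $B(Z\cap D_S)$ is equivalent to a component of $B(Z_K(T'),\cC^{T'})$ for some $T'$, compatibly with the maps from $BT\cong BT'$. The centralizer $Z_K(T')$ is a torus by lemma \ref{linear}. By lemma \ref{isotropy}, all of its isotropy groups on $\cC^{T'}$ are equal to $T'$. So $B(Z\cap D_S)$ is a $BT$-bundle over a component of the manifold $\cC^{T'}/Z_K(T')$. This manifold has finite dimensional cohomology, because it is the quotient of a homotopy finite manifold by a free torus action. The class $c$ restricts to a generator on the fibre, and Leray--Hirsch gives the claim.
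\end{proof}

\begin{proof}[Proof of corollary \ref{ring}]
The ring $R$ is finite dimensional in each degree by \cite{BBS1}. In case (1) there are no circles, so $R$ vanishes in large degrees by theorem \ref{main}.

In case (2) there is at least one circle. The ring $H^*(BN(T))$ is the ring of invariants of $N(T)/Z$ on $H^*(BZ)$. By proposition \ref{chern} it is a non-zero, finitely generated, free $\Q[c^2]$-module, and the kernel of its map to $H^*(BT)$ is nilpotent. Periodicity now follows from theorem \ref{main}.

Choose $j\geq1$ with $4j\geq k_0$. There is a class $q\in R^{4j}$ which restricts to $c^{2j}$ on every $BN(T)$. Multiplication by $q$ is an isomorphism in large degrees. So $R$ is an infinite dimensional, finitely generated $\Q[q]$-module. Hence it is a finitely generated algebra of Krull dimension one.

The kernel $\mathfrak p_T$ of $R\to H^*(BT)$ is a prime ideal. A homogeneous class in every $\mathfrak p_T$ is nilpotent on every $BN(T)$, so it is nilpotent by theorem \ref{main}. For each $T$ there is a class which restricts to $c^{2j}$ on $BN(T)$ and to zero on the other components, so no $\mathfrak p_T$ contains another. Therefore the $\mathfrak p_T$ are exactly the minimal primes.
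\end{proof}

\section{Doubled Handlebodies}

For the rest of the paper $M=U_g$ with $g\geq2$. Every $P_v$ is then $S^3$, and every vertex of $\Gamma$ has valence $n_v\geq3$. We make both the range and the answer explicit.

\subsection{The Range}

\begin{proposition}\label{range}
For every separating system $S\subset U_g$, we have $\delta(D_S)\leq7g-7$.
\end{proposition}

\begin{proof}
We use proposition \ref{model}, with $K=\SO(4)^V\times\SO(3)^E$. Choose a half edge $h_v$ at each vertex. The group $\SO(4)$ acts simply transitively on the oriented orthonormal frames of $S^3$, so we can move the frame labelled $h_v$ to a standard frame at $\infty$. After stereographic projection,
$$\cC/\SO(4)^V=\prod_v\big(\Conf_{n_v-1}(\R^3)\times\SO(3)^{n_v-1}\big).$$
Write $(x_h,A_h)$ for the point and the frame labelled by $h\in H(v)\setminus\{h_v\}$. The group $\SO(3)^E$ acts by
$$x_h\mapsto k_{e(h_v)}x_h,\qquad A_h\mapsto k_{e(h_v)}A_hk_{e(h)}^{-1}.$$

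Form an auxiliary graph with vertex set $E$, with one edge from $e(h_v)$ to $e(h)$ for each such $h$. It is connected and has $2|E|-|V|$ edges, so its rank is $|E|-|V|+1=g$. Choose a spanning tree and a vertex $e_0$ of this graph. The subgroup $\{k_{e_0}=1\}$ acts freely, and each of its orbits contains exactly one point with $A_h=1$ along the tree. So a normal subgroup of $K$ acts freely on $\cC$, with quotient
$$Y=\prod_v\Conf_{n_v-1}(\R^3)\times\SO(3)^g.$$
The remaining copy of $\SO(3)$ acts on $Y$ by rotating the points and conjugating the frames. The pair of $D_S$ is equivalent to the pair of $(\SO(3),Y)$.

The space $\Conf_m(\R^3)$ is equivalent to a complex of dimension $2(m-1)$, and $\sum_v(n_v-2)=2g-2$. So $Y$ is equivalent to a complex of dimension $4(g-1)+3g=7g-4$. The fixed set $Y^{\SO(2)}$ consists of configurations on the axis, with frames in $\SO(2)$. It is equivalent to a disjoint union of $g$-tori. So
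$$Y_\circ=\SO(3)\times_{O(2)}Y^{\SO(2)}$$
is equivalent to a complex of dimension $g+2$. It follows that the map $Y_\circ\to Y$ has no relative cohomology above degree $7g-4$, for any local system.

This map is the principal $\SO(3)$-bundle over the pair of $(\SO(3),Y)$. Let $\mathcal H^*$ be the relative cohomology of the latter pair, with coefficients in a local system $W$. Since $\SO(3)$ is a rational 3-sphere, there is a Gysin sequence
$$H^{q+3}(Y,Y_\circ;W)\longrightarrow\mathcal H^q\xrightarrow{\ p_1\ }\mathcal H^{q+4}.$$
So multiplication by $p_1$ is injective on $\mathcal H^q$ for $q\geq7g-6$. By proposition \ref{model}, $\mathcal H^q$ vanishes for large $q$. Hence it vanishes for all $q\geq7g-6$.
\end{proof}

A separating system in $U_g$ has between $g$ and $3g-3$ spheres, so every chain has $p\leq2g-3$. By corollary \ref{reduce},
$$\delta(\Diff^+(U_g))\leq(7g-7)+(2g-3)=9g-10.$$
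This completes the proof of theorem \ref{main}.

\begin{remark}
An ordering of $n_v-1$ points on the axis is a cyclic ordering of $H(v)$. So the components of $Y^{\SO(2)}$ are the ribbon structures on $\Gamma$. This is the local reason for the appearance of Riemann surfaces.
\end{remark}

\subsection{The Answer}

\begin{proof}[Proof of theorem \ref{handle}]
The manifold $U_g$ has no lens space summands, and it admits an orientation reversing diffeomorphism. By theorem \ref{raymond}, there is exactly one conjugacy class of circles for each pair $(h,s)$ with $2h+s=g+1$ and $s\geq1$. It is represented by the action on $M_\Sigma$, where $\Sigma=\Sigma_{h,s}$.

By lemma \ref{normalizer},
$$Z/T=\big(C^\infty(\Sigma,S^1)/S^1\big)\rtimes\Diff^+(\Sigma).$$
Since $\chi(\Sigma)<0$, the components of this group are contractible \cite{ES,Gra}, and
$$\pi_0(Z/T)=H^1(\Sigma;\Z)\rtimes\Mod_{h,s}.$$
Multiplication by $2$ on $H^1(\Sigma;\Z)$ is an endomorphism of this semidirect product. It acts by $2^b$ on row $b$ of the Hochschild--Serre spectral sequence. So the spectral sequence degenerates, and the eigenspaces split its filtration. Together with proposition \ref{chern}, this gives
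$$H^*(BZ)\cong\bigoplus_{a,b}H^a(\Mod_{h,s};\Lambda^bV_{h,s})\otimes\Q[c].$$

The group $N(T)/Z$ is generated by an orientation reversing diffeomorphism $\psi$ of $\Sigma$. Its lift to $M_\Sigma$ conjugates the coordinate $w$. So it sends $u\in C^\infty(\Sigma,S^1)$ to $\bar u\circ\psi^{-1}$, and it acts on $H^1(\Sigma;\Z)$ by minus the usual action. It also sends $c$ to $-c$. On the summand $H^a(\Mod_{h,s};\Lambda^bV_{h,s})\otimes c^j$, it therefore acts by $(-1)^{b+j}$ times the usual involution. Taking invariants and applying theorem \ref{main} gives the formula.
\end{proof}

As an example, take $g=2$. For the pair of pants, $\Mod_{0,3}$ is the symmetric group on three letters and $V_{0,3}$ is its 2-dimensional irreducible representation, so only $(a,b)=(0,0)$ contributes. For the one-holed torus, $\Mod_{1,1}=SL_2(\Z)$. The contributions are $(0,0)$ with eigenvalue $+1$, and $(0,2)$ with eigenvalue $-1$. So for $k\geq9$, the group $H^k(B\Diff^+(U_2);\Q)$ has dimension three if $4$ divides $k$, and it is zero otherwise.

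\subsection{The Classical Limit}\label{classical}

Let $\beta(g)$ be the sum of any four consecutive Betti numbers of $B\Diff^+(U_g)$ in degrees at least $9g-9$.

\begin{corollary}\label{growth}
We have
$$\beta(g)=\sum_{\substack{2h+s=g+1\\ s\geq 1}}\dim H^*(\Mod_{h,s};\Lambda^*V_{h,s})\;\geq\sum_{2\leq h\leq g/2}\dim H^*(\cM_h;\Q).$$
In particular, $\beta(g)\geq g^{(1-o(1))g}$. If $g\geq8$ then $B\Diff^+(U_g)$ has non-zero rational cohomology in infinitely many odd degrees.
\end{corollary}

\begin{proof}
The spine in proposition \ref{fixed} has dimension at most $2g-3$, so the non-zero terms in theorem \ref{handle} have $a+b\leq3g-3$. An eigenvector in $H^a(\Mod_{h,s};\Lambda^bV_{h,s})$ contributes in degree $a+b+2j$ for all $j\geq0$ of one parity. It therefore contributes exactly once to any four consecutive degrees in the range. This gives the equality.

For $h\geq2$, the moduli space with $s$ unordered marked points fibres over $\cM_h$ as an orbifold. The fibre is an unordered configuration space, with Euler characteristic $\binom{2-2h}{s}\neq0$. By the transfer \cite{BG}, $H^*(\cM_h;\Q)$ injects into $H^*(\Mod_{h,s};\Q)$. This gives the inequality.

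Harer and Zagier showed that the Euler characteristic of $\cM_h$ is asymptotic to $B_{2h}/(2h(2h-2))$, where $B_{2h}$ is a Bernoulli number \cite{HZ}. For $h=\lfloor g/2\rfloor$ its absolute value is $g^{(1+o(1))g}$. The last claim follows from Tommasi's theorem that $H^5(\cM_4;\Q)\neq0$ \cite{Tom}.
\end{proof}

We can now compare the two constructions in the introduction. The partition functions of a cyclic $A_\infty$ algebra lie in $H^*(\Mod_{h,s};\Q)$, or in its twist by the determinant $\Lambda^gV_{h,s}$, according to the parity of the inner product \cite{Kon,Cos}. These are the summands $b=0$ and $b=g$ in theorem \ref{handle}. So all such classes give characteristic classes of 3-manifold bundles.

\begin{corollary}
Let $g\geq2$ and $2h+s=g+1$ with $s\geq1$. Suppose that $z\in H^a(\Mod_{h,s};\Lambda^bV_{h,s})$ has eigenvalue $(-1)^{b+j}$, where $a+b+2j\geq9g-9$. Then there is a unique class in $H^*(B\Diff^+(U_g);\Q)$ which restricts to $z\,c^j$ on the normalizer of the circle with orbit space $\Sigma_{h,s}$, and to zero on the normalizers of the circles not conjugate to it.
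\end{corollary}

The classes available at level 0 are those pulled back along $B\Diff^+(U_g)\to B\Out(F_g)$. The group $\Out(F_g)$ has virtual cohomological dimension $2g-3$ \cite{CV}, so these classes contribute nothing in the range of theorem \ref{handle}. In this range, the cohomology that is lost by passing to mapping class groups of 3-manifolds is exactly the cohomology of the moduli spaces of Riemann surfaces, with the coefficients $\Lambda^*V_{h,s}$.

\end{document}
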